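\documentclass[12pt]{amsart}
\usepackage{a4wide,hyperref,amsmath,amssymb}

\title[Positive second Lyapunov exponent]{On the positivity of the second Lyapunov exponent of the Selmer, Brun, and Jacobi--Perron algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}
\begin{abstract}
We prove that the Selmer, Brun, and Jacobi--Perron algorithms have a positive second Lyapunov exponent in all sufficiently large dimensions, so that strong convergence fails almost everywhere. This disproves conjectures of Lagarias and Hardcastle and confirms a numerical prediction of Berth\'e, Steiner, and Thuswaldner. For Selmer's algorithm we obtain positivity in every dimension $d\ge 50$, and we show that the uniform approximation exponent is asymptotic to $4\pi^2/(d^2\log 2)$.
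\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with the convergence of multidimensional continued fraction algorithms in high dimension. By work of Lagarias~\cite{Lag93}, the typical quality of the approximations produced by an algorithm $A$ is given by its \emph{uniform approximation exponent} $\eta^*(A)=1-\lambda_2(A)/\lambda_1(A)$, where $\lambda_1(A)\ge\lambda_2(A)\ge\cdots$ are the Lyapunov exponents. The algorithm is almost everywhere strongly convergent if $\lambda_2(A)<0$, and almost nowhere strongly convergent if $\lambda_2(A)>0$.

For the classical algorithms, the sign of $\lambda_2$ has been determined only in dimensions $d=2$ and $d=3$, and there it is negative in all known cases. For the Jacobi--Perron algorithm $A_J$ with $d=2$ this rests on an inequality of Paley and Ursell~\cite{PU30}; see \cite[Chapter~16]{Sch00}. Brun's algorithm $A_B$ was treated by Fujita, Ito, Keane, and Ohtsuki~\cite{FIKO} for $d=2$, and by Hardcastle~\cite{Har02}, following \cite{HK02}, for $d=3$. For Selmer's algorithm $A_S$, Nakaishi~\cite{Nak06} settled the case $d=2$. Berth\'e, Steiner, and Thuswaldner~\cite{BST21} gave explicit negative upper bounds for $\lambda_2(A_S)$ when $d=2$ and $d=3$.

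Negativity in every dimension was conjectured by Lagarias \cite[Conjecture~1.2]{Lag93} for $A_J$ and by Hardcastle~\cite{Har02} for $A_B$. The simulations in \cite{BST21} point the other way. They suggest that $\lambda_2(A_S)>0$ for $d\ge4$, and that $\lambda_2(A_B)>0$ and $\lambda_2(A_J)>0$ for $d\ge10$. Later accounts \cite{BDK24,ILT26} still report this as a numerical observation, and we know of no earlier proof of positivity for any of these algorithms in any dimension.

We prove positivity for all three algorithms when $d$ is large. For Selmer's algorithm we show that
\[
\eta^*(A_S)<\Big(\frac{50}{d}\Big)^2\quad(d\ge50),\qquad\quad \eta^*(A_S)\sim\frac{4\pi^2}{d^2\log2}\quad(d\to\infty);
\]
see Theorems~\ref{thm:S} and~\ref{thm:Sasym}. For the other two we show that
\[
\limsup_{d\to\infty}\eta^*(A_B)\le\frac{15}{16},\qquad\quad \lambda_2(A_J)\ge\frac1{(\log d)^2}\quad(d\text{ large});
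\]
see Theorems~\ref{thm:B} and~\ref{thm:J}. Both conjectures are therefore false. We do not reach the thresholds $4$, $10$, and $10$ suggested by the simulations. None of the proofs is computer assisted.

The subadditivity method of \cite{HK02,BST21} yields only upper bounds for $\lambda_2$. To get lower bounds, we view each algorithm as a Markov chain and estimate an expected logarithmic growth in one step. For Selmer's algorithm the chain is a random averaging process. The gap $\lambda_1-\lambda_2$ as a rate of averaging, and the variance as a Lyapunov function, are familiar from consensus algorithms \cite{GG19,TN11}. We compare the variance with a slowly decaying Fourier mode, in the spirit of Wilson's lower bounds for mixing times~\cite{Wil03}. For the other two algorithms we follow volumes of subspaces, as Newman~\cite{New86} did for independent matrices, but in weighted norms adapted to the algorithm.

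The paper is organized as follows. Section~\ref{sec:cf} fixes the notation, and Section~\ref{sec:second} contains the tools for estimating volumes. Sections~\ref{sec:Selmer}, \ref{sec:Brun}, and~\ref{sec:JP} are devoted to the three algorithms and are independent of each other. In Section~\ref{sec:comp} we compare the results and say what remains open.

\section{Multidimensional continued fraction algorithms}\label{sec:cf}
We use the conventions of \cite{BST21} and write $m=d+1$ throughout. An algorithm consists of a map $T$ on a set $\Delta\subset[0,1]^d$ and of nonnegative matrices $A(\bx)\in\mathrm{GL}(m,\mathbb{Z})$ such that the row vector $(1,\bx)$ is a positive multiple of $(1,T\bx)A(\bx)$. Its cocycle is
\[
A^{(n)}(\bx)=A(T^{n-1}\bx)\cdots A(T\bx)A(\bx).
\]
Denote the rows of this matrix by $(q_i^{(n)},\mathbf{p}_i^{(n)})$, $0\le i\le d$. The algorithm is \emph{strongly convergent} at $\bx$ if $\mathbf{p}_i^{(n)}-q_i^{(n)}\bx\to\mathbf{0}$ for all $i$. Its uniform approximation exponent at $\bx$ is the supremum of the numbers $\eta$ such that $\|\bx-\mathbf{p}_i^{(n)}/q_i^{(n)}\|<(q_i^{(n)})^{-\eta}$ for all $i$ and all large~$n$.

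We rely on the following known facts; see \cite[Theorem~4.1 and Sections~5--6]{Lag93}, \cite{Sch00}, and \cite[Sections~2--3]{BST21}.

\begin{proposition}\label{prop:known}
Let $A$ be the Brun algorithm, the Jacobi--Perron algorithm, or the Selmer algorithm on its absorbing set. Then $T$ has an ergodic invariant probability measure $\mu$ equivalent to Lebesgue measure, and for $1\le k\le m$ we have
\begin{equation}\label{eq:ose}
\lim_{n\to\infty}\frac1n\log\|\wedge^kA^{(n)}(\bx)\|=\lambda_1+\cdots+\lambda_k
\end{equation}
almost everywhere and in $L^1(\mu)$, with $\lambda_1>0$. For almost all $\bx$, the uniform approximation exponent equals $\eta^*(A)=1-\lambda_2/\lambda_1$, and
\[
\lim_{n\to\infty}\frac1n\log\max_i\|\mathbf{p}_i^{(n)}-q_i^{(n)}\bx\|=\lambda_2.
\]
In particular, if $\lambda_2>0$, then $A$ is strongly convergent only on a null set.
\end{proposition}

The letters $c$ and $C$ denote positive absolute constants, unless defined otherwise. Constants implied by $O(\cdot)$ are absolute, and $o(\cdot)$ refers to $d\to\infty$. We write $\E[Y;B]$ for $\E[Y1_B]$.

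\section{The second Lyapunov exponent}\label{sec:second}
The first exponent is easy to read off. If $\by$ is a positive vector and $M$ is a nonnegative matrix, then
\begin{equation}\label{eq:pos}
\|\by M\|/\|\by\|\le\|M\|\le\sqrt m\,\|\by M\|/\min\nolimits_iy_i .
\end{equation}
Hence $\lambda_1$ is the growth rate of positive vectors, provided the logarithms of the ratios of their entries have bounded expectation.

To bound $\lambda_2$ from below we use volumes. Let $U$ be a $k$-dimensional space of column vectors and let $\Pi$ be the orthogonal projection onto $U$. Then
\[
\sum\nolimits_j\Pi_{ij}^2=\Pi_{ii}\le1,\qquad\sum\nolimits_i\Pi_{ii}=k.
\]
Let $X(M,U)$ be the square of the factor by which the matrix $M$ multiplies $k$-dimensional volume in~$U$.

Choose $\bx$ at random, with a law for which \eqref{eq:ose} holds in $L^1$. Let $W_n$ be random invertible diagonal matrices such that $\E|\log\|W_n^{\pm1}\||$ is bounded in $n$. Fix $U$ and put
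\[
U_n=W_nA^{(n)}(\bx)U,\qquad X_n=X\big(W_{n+1}A(T^n\bx)W_n^{-1},U_n\big).
\]
Since $X_0\cdots X_{n-1}\le\|\wedge^k(W_nA^{(n)}W_0^{-1})\|^2$, we have
\begin{equation}\label{eq:vol}
\lambda_1+(k-1)\lambda_2\ge\lambda_1+\cdots+\lambda_k\ge\frac12\liminf_{n\to\infty}\E\log X_n.
\end{equation}

\begin{lemma}\label{lem:row}
Let $M$ be an invertible matrix obtained from the identity by replacing the first row by $\bb^{\mathsf T}$. Then
\[
X(M,U)=(1-\Pi_{11})(1+\|\Pi\bb\|^2)+(\Pi\bb)_1^2\le1+\|\bb\|^2.
\]
The orthogonal projection $\Pi'$ onto $MU$ satisfies $\sum_i|\Pi'_{ii}-\Pi_{ii}|\le2$.
\end{lemma}

\begin{proof}
Let the columns of $O$ be an orthonormal basis of $U$, and put $\alpha=O^{\mathsf T}\mathbf{e}_1$ and $\beta=O^{\mathsf T}\bb$. Then
\[
X(M,U)=\det(I-\alpha\alpha^{\mathsf T}+\beta\beta^{\mathsf T})=(1-\|\alpha\|^2)(1+\|\beta\|^2)+(\alpha^{\mathsf T}\beta)^2.
\]
This is the formula, and the upper bound follows from the Cauchy--Schwarz inequality. As $M-I$ has rank at most one, $U$ and $MU$ share a subspace of dimension $k-1$. Thus $\Pi'-\Pi$ is a difference of two orthogonal projections of rank one.
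\end{proof}

\begin{lemma}\label{lem:PZ}
Let $a_i$ be independent random variables, each uniform on a set $\{0,\ldots,h_i\}$. Let $Y=\bv_0+\sum_ia_i\bv_i$ with fixed vectors $\bv_i$. Then $\PP(\|Y\|^2\ge\frac12\E\|Y\|^2)\ge\frac1{12}$.
\end{lemma}

\begin{proof}
The variables $a_i-\E a_i$ are symmetric and have kurtosis at most $3$. Expanding the fourth power gives $\E Y_j^4\le3(\E Y_j^2)^2$ for each coordinate $Y_j$. Minkowski's inequality then gives $\E\|Y\|^4\le3(\E\|Y\|^2)^2$, and the Paley--Zygmund inequality applies.
\end{proof}

\section{Selmer algorithm}\label{sec:Selmer}
\subsection{Definition}
Selmer's algorithm subtracts the smallest entry of a vector from the largest and sorts the result. Almost every orbit is absorbed by
\[
\Delta_S=\{\bx:\ 1\ge x_1\ge\cdots\ge x_d>0,\ x_{d-1}+x_d\ge1\},
\]
where the invariant measure $\mu_S$ has density proportional to $1/(x_1\cdots x_d)$; see \cite[Theorem~22]{Sch00}. On this set $A_S$ takes two values $S_a$ and $S_b$, given by
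\begin{align*}
\by S_a&=(y_{d-1}+y_d,\,y_0,\ldots,y_{d-2},\,y_{d-1}),\\
\by S_b&=(y_{d-1}+y_d,\,y_0,\ldots,y_{d-2},\,y_d).
\end{align*}
Both inverse branches are defined on the whole of $\Delta_S$.

\begin{theorem}\label{thm:S}
For every $d\ge50$ we have $\eta^*(A_S)<(50/d)^2$. In particular, $\lambda_2(A_S)>0$, and the Selmer algorithm is almost nowhere strongly convergent.
\end{theorem}

\begin{theorem}\label{thm:Sasym}
As $d\to\infty$ we have
\[
\lambda_1(A_S)\sim\frac{\log2}{d},\qquad\lambda_1(A_S)-\lambda_2(A_S)\sim\frac{4\pi^2}{d^3},\qquad\eta^*(A_S)\sim\frac{4\pi^2}{d^2\log2}.
\]
\end{theorem}

In the rest of this section we assume $d\ge50$.

\subsection{The reversed chain}
Put
\[
p=\frac{y_{d-1}}{y_{d-1}+y_d}\in[\tfrac12,1),\qquad q=2p-1.
\]
The homogeneous density $h(\by)=1/(y_0\cdots y_d)$ satisfies $h(\by S_b)=ph(\by)$ and $h(\by S_a)=(1-p)h(\by)$. Hence the time reversal of the algorithm is the Markov chain that multiplies $\by$ by $S_b$ with probability $p$ and by $S_a$ with probability $1-p$.

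\begin{lemma}\label{lem:p}
We have $\frac{d-1}{d^2}\log2\le\lambda_1\le\frac1d\log2$. Under $\mu_S$,
\[
\PP(q>\tfrac18)\le\frac{14.4}{d^3},\qquad\E\Big[\frac{q^2}{1-q^2};\,q\le\tfrac18\Big]\le\frac{8}{7d(d+1)},\qquad\PP(q>d^{-1/2})\le Ce^{-c\sqrt d}.
\]
\end{lemma}

\begin{proof}
Let $S=x_{d-1}+x_d$. After integrating out $x_1,\ldots,x_{d-2}$, the law of $(S,p)$ is proportional to
\[
\Big(\log\frac1{pS}\Big)^{d-2}\,\frac{\mathrm{d}S}{S}\,\frac{\mathrm{d}p}{p(1-p)},\qquad1\le S\le\frac1p.
\]
So $\tau=\log(1/p)$ has density proportional to $\tau^{d-2}\cdot\tau/(1-e^{-\tau})$ on $[0,\log2]$, and $\E[\log S\mid p]=\tau/d$. The factor $\tau/(1-e^{-\tau})$ is increasing. Therefore $s=\log_2(1+q)=1-\tau/\log2$ satisfies
\[
\PP(s>s_0)\le(1-s_0)^{d-1},\qquad\E s\le\frac1d,\qquad\E s^2\le\frac2{d(d+1)}.
\]
A step of the chain multiplies $y_0$ by $S$, and $\log x_d\ge\log(1-p)$ is integrable. Thus $\lambda_1=\E\log S=\E\tau/d$ by \eqref{eq:pos}, which gives the first assertion. The others follow from $s\ge q$, from $1-\log_2\frac98<0.831$ and $d^3\,0.831^{d-1}\le14.4$, and from $q\le\frac34s$ for $q\le\frac18$.
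\end{proof}

Apply the same matrices to a second row vector $\bv$, and put $r_j=v_j/y_j$. With
\[
a=pr_{d-1}+(1-p)r_d,\qquad\delta=r_d-r_{d-1},
\]
one step replaces $\br$ by $\br'=(a,r_0,\ldots,r_{d-2},r_d')$, where $r'_d=r_d$ for $S_b$ and $r'_d=r_{d-1}$ for $S_a$. Let $V(\br)=\sum_j(r_j-\bar r)^2$, where $\bar r$ is the arithmetic mean of the entries. The step commutes with adding constants and with scaling. So we may normalize $\br$ before each step by $\bar r=0$ and $V(\br)=1$. Then
\[
a^2\le\tfrac12(1+q^2),\qquad\delta^2\le2.
\]

Write $\E_0$ for the expectation over one step, given the present state $(\bx,\br)$. Let $\xi=(1-p)\delta$ for $S_b$ and $\xi=-p\delta$ for $S_a$, and put
\[
\nu=1+\tfrac1m,\qquad w=\nu p(1-p)\delta^2 .
\]
Then $\E_0\xi=0$ and $\nu\E_0\xi^2=w$. Up to order, $\br'$ arises from $\br$ by replacing an entry equal to $a-\xi$ by~$a$. Consequently
\begin{equation}\label{eq:V}
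V':=V(\br')=1+2a\xi-\nu\xi^2=(1+\beta_+\xi)(1+\beta_-\xi),\qquad\beta_\pm=a\pm\sqrt{a^2+\nu}.
\end{equation}
The step is invertible, so $V'>0$. One of the two factors is at least $1$, so both are positive. For $\beta_-\le\beta\le\beta_+$ we may therefore define
\[
\phi(\beta)=-\E_0\log(1+\beta\xi),\qquad H=-\E_0\log V'=\phi(\beta_+)+\phi(\beta_-).
\]
The function $\phi$ is convex and nonnegative, and $\phi(0)=0$.

\begin{lemma}\label{lem:step}
We always have $V'\ge\frac12(1-p)^2$, $H\le3\log2$, and
\begin{equation}\label{eq:philow}
\phi(\beta_\pm)\ge\frac{(1-q^2)\,w}{2\,(|a|+\sqrt{a^2+1})^2}.
\end{equation}
If $q\le\frac18$, then $\phi(\beta_\pm)\ge0.13\,w$ and $H\le3w$.
\end{lemma}

\begin{proof}
Subtract the mean of $\br'$ from all entries of $\br$ and $\br'$. For $S_b$, the discarded entry is $(r'_0-(1-p)r'_d)/p$. Thus $1\le V'+V'(1+(1-p)^2)/p^2\le2V'/p^2$. In the same way $1\le2V'/(1-p)^2$ for $S_a$. This proves the first two bounds.

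Differentiation gives
\[
\phi'(\beta)=\frac{\beta\,p(1-p)\delta^2}{(1+\beta(1-p)\delta)(1-\beta p\delta)}.
\]
The denominator is at most $1/(4p(1-p))=1/(1-q^2)$, so $\phi(\beta)\ge\frac12(1-q^2)\beta^2w/\nu$. As $\beta_\pm^2\ge\nu/(|a|+\sqrt{a^2+1})^2$, we obtain \eqref{eq:philow}.

Now let $q\le\frac18$. Then $(|a|+\sqrt{a^2+1})^2<3.77$, and $\phi(\beta_\pm)\ge0.13w$ follows. To bound $H$, put $\sigma=r_{d-1}+r_d$. Since $\xi^2=p(1-p)\delta^2-q\delta\xi$ and $2a=\sigma-q\delta$, we have
\[
V'=1-w+\gamma\xi,\qquad\gamma=\sigma+q\delta/m.
\]
The normalization of $\br$ implies $\sigma^2\le(1-\frac2m)(2-\delta^2)$. By the Cauchy--Schwarz inequality,
\[
\gamma^2\le2-\delta^2+\frac{q^2\delta^2}{2m}\le2-0.9998\,\delta^2.
\]
Put $y=p\delta^2$. Then $w=\nu(1-p)y\ge\frac7{16}y$ and $2w+2py=2y+\frac{2w}{m+1}$. Therefore
\[
f:=(1-w)^2-\gamma^2p^2\delta^2\ge1-2y+0.9998\,y^2+w^2-\tfrac1{26}w.
\]
The function $w\mapsto w^2-\frac1{26}w-e^{-6w}$ is increasing on $[0,\infty)$, so
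\[
f-e^{-6w}\ge1-2.02\,y+1.19\,y^2-e^{-21y/8}.
\]
The right side is nonnegative. Indeed, $(1-2.02y+1.19y^2)e^{21y/8}$ equals $1$ at $y=0$ and tends to infinity. Its derivative has the sign of $0.605-2.9225y+3.12375y^2$. So its only local minimum in $(0,\infty)$ is at $y=0.626\ldots$, where the value is $1.04\ldots$.

Finally, $w<1$, and $\xi$ has mean zero and lies in $[-p|\delta|,p|\delta|]$. Concavity of the logarithm gives $\E_0\log V'\ge\frac12\log f\ge-3w$.
\end{proof}

The next lemma is a version of the formula of Furstenberg and Kifer~\cite{FK83}.

\begin{lemma}\label{lem:stat}
The normalized chain $(\bx,\br)$ has a stationary law with first marginal $\mu_S$ such that $\E H=2(\lambda_1-\lambda_2)$.
\end{lemma}

\begin{proof}
Start with $\bx$ distributed according to $\mu_S$ and with an independent Gaussian vector $\bv$, and do not normalize. If $\bx_n$ is the state after $n$ steps, then $\by$ and $\bv$ have been multiplied by $A_S^{(n)}(\bx_n)$. The vector $\by$ grows at rate $\lambda_1$, and $\bv$ is generic. By the Oseledets theorem, $\by\wedge\bv$ grows at rate $\lambda_1+\lambda_2$. This holds almost surely and also in expectation, since there are only two matrices. Moreover,
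\[
my_d^4\,V(\br)\le\|\by\wedge\bv\|^2\le my_0^4\,V(\br).
\]
So the Ces\`aro averages of $\E H$ along the chain tend to $2(\lambda_1-\lambda_2)$. The laws of the normalized chain are tight, because their first marginal is fixed. The transition is continuous, and $H$ is bounded and continuous. Any weak limit point of the Ces\`aro averages of these laws is therefore as required.
\end{proof}

From now on all expectations refer to this stationary chain.

\subsection{Second Lyapunov exponent, $d\ge50$}
Put $\theta=2\pi/d$. The following root is the reciprocal of an eigenvalue of the mean step for $p=\frac12$.

\begin{lemma}\label{lem:root}
There is a complex number $z\ne1$ with
\[
z^d=2-z,\qquad0\le\log|z|\le\theta^2/d,\qquad|1-z^{-1}|\le\theta.
\]
As $d\to\infty$, it satisfies $\arg z=\theta+O(d^{-2})$ and $\log|z|\sim4\pi^2/d^3$.
\end{lemma}

\begin{proof}
For $0\le\vartheta\le\theta$, consider the equation
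\[
\rho^{2d}=|2-\rho e^{i\vartheta}|^2=(2-\rho)^2+4\rho(1-\cos\vartheta).
\]
On $[1,\frac32]$ the left side increases and the right side decreases. There is a unique solution $\rho$ in this interval, and it is continuous in $\vartheta$. The function $d\vartheta-\arg(2-\rho e^{i\vartheta})$ vanishes at $0$ and is at least $2\pi$ at $\theta$. Choose $\vartheta$ where it equals $2\pi$, and let $z=\rho e^{i\vartheta}$.

We have $\rho^{2d}\le2-\rho+2\rho\theta^2\le1+2\theta^2$, which bounds $\log\rho$. In particular $1-\rho^{-1}\le\theta^2$, and hence $|1-z^{-1}|^2\le(1-\rho^{-1})^2+\theta^2/\rho\le\theta^2$. The last assertions follow from $\arg(2-z)=O(1/d)$ and $\rho^{2d}=1+2\vartheta^2+O(d^{-3})$.
\end{proof}

The linear form
\[
\ell(\br)=r_d+\sum_{j=0}^{d-1}z^{d-1-j}r_j
\]
vanishes on constant vectors. Using $z^{d-1}=2z^{-1}-1$, $r'_d-a=q\delta+\xi$, and $2a-r_{d-1}-r_d=-q\delta$, we find
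\[
\ell(\br')=u+\xi,\qquad u=z^{-1}\ell(\br)+(1-z^{-1})q\delta .
\]
Our Lyapunov function is the bounded function
\[
\psi(\br)=\log\Big(1+\frac{\nu|\ell(\br)|^2}{V(\br)}\Big).
\]
It is chosen so that the terms in $\xi^2$ cancel. By \eqref{eq:V},
\[
V'+\nu|\ell(\br')|^2=(1+\nu|u|^2)(1+\beta\xi),\qquad\beta=\frac{2(a+\nu\operatorname{Re}u)}{1+\nu|u|^2}.
\]
Here $\beta_-\le\beta\le\beta_+$, because for real $x$ we have
\[
\beta_\pm(1+\nu x^2)-2(a+\nu x)=\frac{\nu}{\beta_\pm}(1-\beta_\pm x)^2 .
\]
Write $\psi=\psi(\br)$ and $\psi'=\psi(\br')$, and put
\[
G=H-\phi(\beta),\qquad R=\psi-\log(1+\nu|u|^2).
\]
Then
\begin{equation}\label{eq:drift}
\psi'-\psi=-R+\log(1+\beta\xi)-\log V',\qquad\E_0(\psi'-\psi)=G-R.
\end{equation}
By stationarity and by convexity of $\phi$,
\begin{equation}\label{eq:GR}
\E G=\E R,\qquad G\ge\min\{\phi(\beta_+),\phi(\beta_-)\}\ge0.
\end{equation}
The function $x\mapsto\log(1+|x|^2)$ is $1$-Lipschitz on $\mathbb{C}$, so
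\begin{equation}\label{eq:R}
|R|\le2\log|z|+\sqrt\nu\,\theta q|\delta|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:S}]
The last term of \eqref{eq:R} never exceeds $\sqrt{2\nu}\,\theta<0.18$. It also satisfies
\[
\sqrt\nu\,\theta q|\delta|=2\theta q\sqrt{\frac{w}{1-q^2}}\le0.03\,w+\frac{100}3\,\frac{\theta^2q^2}{1-q^2}.
\]
We use the second bound when $q\le\frac18$ and the first otherwise. Then \eqref{eq:GR} and Lemmas~\ref{lem:p}, \ref{lem:step}, and~\ref{lem:root} give
\begin{equation}\label{eq:Ew}
0.1\,\E[w;\,q\le\tfrac18]\le\frac{2\theta^2}{d}+\frac{800\,\theta^2}{21\,d(d+1)}+\frac{0.18\cdot14.4}{d^3}\le\frac{111.1}{d^3}.
\end{equation}
By Lemmas~\ref{lem:stat} and~\ref{lem:step},
\[
2(\lambda_1-\lambda_2)=\E H\le\frac{3\cdot1111+14.4\cdot3\log2}{d^3}\le\frac{3363}{d^3}.
\]
Since $2\lambda_1\ge1.358/d$, we conclude that $\eta^*(A_S)<2480/d^2$.
\end{proof}

\subsection{Second Lyapunov exponent, $d\to\infty$}
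The idea is that $\psi$ is typically large, so that $V$ decays at the same rate as $|\ell|^2$.

\begin{proof}[Proof of Theorem~\ref{thm:Sasym}]
The estimate for $\lambda_1$ is in Lemma~\ref{lem:p}. By Lemma~\ref{lem:stat} it remains to prove that $\E H\sim8\pi^2/d^3$.

The variables $w$, $G$, $H$, and $R$ are bounded, so the event $q>d^{-1/2}$ contributes $O(e^{-c\sqrt d})$ to their expectations. By \eqref{eq:Ew} and Lemma~\ref{lem:p}, we have $\E\delta^2=O(d^{-3})$ and $\E q^2=O(d^{-2})$. Hence $\theta\,\E[q|\delta|]=o(d^{-3})$. From the definition of $u$ we get
\begin{equation}\label{eq:Rasym}
R=8\pi^2d^{-3}(1-e^{-\psi})+R_1,\qquad\E|R_1|=o(d^{-3}).
\end{equation}

\emph{Step 1: a weighted form of \eqref{eq:GR}.}
For $q\le\frac18$, the factors in \eqref{eq:V} are bounded away from $0$ and $\infty$, and $1+\beta\xi$ lies between them. By \eqref{eq:drift} and \eqref{eq:R},
\begin{equation}\label{eq:incr}
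|\log V'|+|\psi'-\psi|=O(|\delta|+d^{-3}).
\end{equation}
For $0<\varepsilon\le\frac12$ and $q\le\frac18$ it follows that
\[
\E_0e^{-\varepsilon(\psi'-\psi)}\le1-\varepsilon(G-R)+C\varepsilon^2(w+d^{-6}).
\]
Fix $\varepsilon$ with $C\varepsilon\le0.01$, and put $Z=e^{-\varepsilon\psi}\in(0,1]$ and $F=G-0.01w$. Multiply the last inequality by $Z$ and use stationarity. This gives
\begin{equation}\label{eq:upper}
\E[ZF]\le8\pi^2d^{-3}\,\E Z+o(d^{-3}).
\end{equation}
By Lemma~\ref{lem:step}, we have $F\ge0.12w$ if $q\le\frac18$, and $F\ge(0.49-o(1))\delta^2/4$ if $a$ and $q$ are $o(1)$.

\emph{Step 2: $\E Z\to0$.}
We follow the chain for $d$ steps and indicate time by a subscript. The entries of the vector at time $0$ are still denoted by $r_j$, now with $j\in\mathbb{Z}/m\mathbb{Z}$. Let $\tilde\delta_t$ be the value that $\delta$ takes at time $t$ if we do not normalize after time $0$. The event
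\[
\Omega=\Big\{\sum_{-1\le t<d}|\delta_t|\le d^{-1/4},\ \max_{-1\le t<d}q_t\le d^{-1/2}\Big\}
\]
has probability $1-o(1)$, as $\E|\delta|=O(d^{-3/2})$. On $\Omega$, \eqref{eq:incr} gives $\tilde\delta_t=(1+o(1))\delta_t$ and $Z_t=(1+o(1))Z_0$, uniformly for $0\le t<d$.

At time $t<d$, position $d-1$ holds the entry $r_{d-1-t}$. For $t\ge1$, position $d$ holds one of the two entries compared at time $t-1$. Also, $r_0$ and $r_d$ come from the comparison at time $-1$. On $\Omega$ we therefore have
\[
|r_j-r_{j+1}|\le2(|\delta_{d-1-j}|+|\delta_{d-2-j}|)\quad(0\le j<d),\qquad|r_d-r_0|\le2|\delta_{-1}|.
\]
This has two consequences. First, the oscillation of $\br$ is $o(1)$ on $\Omega$. Averaging does not increase it, so all $a_t$ are $o(1)$ on $\Omega$. Second,
\begin{equation}\label{eq:grad}
\E[(r_j-r_{j+1})^2;\,\Omega]=O(d^{-3})\qquad(j\in\mathbb{Z}/m\mathbb{Z}).
\end{equation}
Fix a large number $\Lambda$. By \eqref{eq:grad}, the event $B=\{\sum_j(r_j-r_{j+1})^2\le\Lambda d^{-2}\}$ has probability at least $1-C/\Lambda-o(1)$. Stationarity gives
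\[
d\,\E[ZF]=\E\sum_{0\le t<d}Z_tF_t\ge\frac{0.49-o(1)}4\,\E\Big[Z_0\sum_{0\le t<d}\tilde\delta_t^2;\ \Omega\cap B\Big]-o(d^{-2}).
\]

For $1\le J\le5$ and $J\le t<d$, let $E_{t,J}$ be the event that the $J$ steps leading to time $t$ use $S_a,S_b,\ldots,S_b$, in this order. For fixed $t$ these events are disjoint, and on $E_{t,J}$ we have $\tilde\delta_t=r_{j+J}-r_j$ with $j=d-1-t$. Thus
\[
\sum_t\tilde\delta_t^2\ge\sum_{J,t}1_{E_{t,J}}(r_{d-1-t+J}-r_{d-1-t})^2.
\]
On $B$ the right side is $O(\Lambda d^{-2})$. So we may drop the restriction to $\Omega$ at a cost of $o(d^{-2})$. Since $p\ge\frac12$, the probability of $E_{t,J}$, given the chain up to time $t-J$, is at least $2^{-J}(1-q_{t-J})$. We obtain
\[
d\,\E[ZF]\ge\frac{0.49-o(1)}4\,\E[Z_0\mathcal{E};B]-o(d^{-2}),\qquad\mathcal{E}=\sum_{J=1}^52^{-J}\sum_{j\in\mathbb{Z}/m\mathbb{Z}}(r_{j+J}-r_j)^2.
\]
Here we have added a bounded number of terms to complete the cyclic sums. By \eqref{eq:grad}, they contribute $o(d^{-2})$.

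Let $\hat r_k$ be the discrete Fourier coefficients of $\br$, normalized by $\sum_k|\hat r_k|^2=1$. Note that $\hat r_0=0$ and $\sum_{J\le5}J^22^{-J}>4.4$. Hence, for large $d$,
\[
\mathcal{E}\ge4.4\cdot16\pi^2d^{-2}\,(1-2|\hat r_1|^2).
\]
Lemma~\ref{lem:root} gives $|\hat r_1|\le|\ell(\br)|/\sqrt m+o(1)$ and $|\ell(\br)|^2=O(d)$. Therefore $Z_0|\hat r_1|^2=o(1)$ uniformly. Since $0.49\cdot4\cdot4.4>8.6$, comparison with \eqref{eq:upper} yields
\[
8.6\,(\E Z-C/\Lambda)\le8\,\E Z+o(1).
\]
As $\Lambda$ is arbitrary, $\E Z\to0$.

\emph{Step 3: conclusion.}
By \eqref{eq:upper} we now have $\E[Zw]=o(d^{-3})$. Moreover, $|\beta|=O(e^{-\psi/2})=O(Z)$. For $q\le\frac18$, convexity of $\phi$ gives $\phi(\beta)=O(|\beta|H)=O(Zw)$. Finally $e^{-\psi}\le Z$, so \eqref{eq:GR} and \eqref{eq:Rasym} show that
\[
\E H=\E R+\E\phi(\beta)=8\pi^2d^{-3}+o(d^{-3}).\qedhere
\]
\end{proof}

\section{Brun and modified Jacobi--Perron algorithms}\label{sec:Brun}
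\subsection{Definition}
Brun's algorithm subtracts the second largest entry from the largest. Grouping consecutive subtractions of the same entry gives the modified Jacobi--Perron algorithm; see \cite[Section~6.2]{Sch00}. We use its unordered form. For $\bx\in[0,1]^d$, let $x_j$ be the largest coordinate and let $a=\lfloor1/x_j\rfloor$. The vector $(1,\bx)$ is replaced by $\by'$, where $y_0'=x_j$, $y_j'=1-ax_j$, and $y_i'=x_i$ otherwise. The corresponding matrix $A$ acts on column vectors by
\[
(Au)_0=au_0+u_j,\qquad(Au)_j=u_0,\qquad(Au)_i=u_i\quad(i\ne0,j).
\]
Up to permutation matrices, the products $A^{(n)}$ form a subsequence of the products $A_B^{(n)}$. So the two algorithms have the same ratio $\lambda_2/\lambda_1$.

\begin{theorem}\label{thm:B}
We have $\limsup_{d\to\infty}\eta^*(A_B)\le\frac{15}{16}$. In particular, for all sufficiently large $d$ we have $\lambda_2(A_B)>0$, and the Brun and modified Jacobi--Perron algorithms are almost nowhere strongly convergent.
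\end{theorem}

\subsection{The natural extension}
We use the classical model of the natural extension; cf.\ \cite{AN93,HK02}. For $\bc\in[0,1]^d$ put
\[
\tau=a+c_j,\qquad c_j'=1/\tau,\qquad c_i'=c_i/\tau\quad(i\ne j),
\]
so that $A(1,\bc)^{\mathsf T}=\tau(1,\bc')^{\mathsf T}$. The digits $j$ and $a$ can be read off from $\bc'$, and $(\bx,\bc)\mapsto(T\bx,\bc')$ is a bijection of $[0,1]^{2d}$ up to null sets. Its Jacobian is $(x_j\tau)^{-m}$, and $1+\bx\cdot\bc=x_j\tau\,(1+T\bx\cdot\bc')$. Hence it preserves the probability measure with density proportional to $(1+\bx\cdot\bc)^{-m}$.

We add a variable $t>0$ and give $(\bx,\bc,t)$ the density proportional to
\[
t^de^{-t}\prod_{i=1}^de^{-tx_ic_i}.
\]
The law of $(\bx,\bc)$ is unchanged, and $\E t\le m$. Given all other variables, each $x_i$ and each $c_i$ has density at most $1+t$. Therefore
\begin{equation}\label{eq:Bsmall}
\PP(x_i<\varepsilon)\le(d+2)\varepsilon,\qquad\PP(c_i<\varepsilon)\le(d+2)\varepsilon.
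\end{equation}
By \eqref{eq:pos}, the first exponent of $A$ is $\lambda_1=\E\log\tau=\E\log(1/x_j)$.

Let $N$ be the number of indices $i$ with $tc_i\le1$, and put $N_0=d/(8\log d)$.

\begin{lemma}\label{lem:B}
We have $\lambda_1\ge1/d$ and $\PP(j=i\mid\bc,t)\le2/N$ for all $i$. The event
\[
\mathcal{G}=\{N\ge N_0,\ a=1,\ c_j\ge d^{-2}\}
\]
has probability $1-O(d^{-1}\log d)$.
\end{lemma}

\begin{proof}
Given $(\bc,t)$, the $x_i$ are independent, with distribution functions
\[
F_i(x)=\frac{1-e^{-tc_ix}}{1-e^{-tc_i}}\ge x.
\]
So $F=\prod_iF_i\ge x^d$, and $\lambda_1\ge1/d$. The quantity $xF_i'/F_i=tc_ix/(e^{tc_ix}-1)$ is at most $1$, and it is at least $\frac12$ if $tc_i\le1$. Thus $F_i'/F_i\le(2/N)F'/F$ and $F(x)\le x^{N/2}$. It follows that
\[
\PP(j=i\mid\bc,t)=\int_0^1\frac{F_i'}{F_i}\,F\,\mathrm{d}x\le\frac2N,\qquad\PP(a\ge2\mid\bc,t)\le2^{-N/2}.
\]

Given $t$, the $c_i$ are independent with density proportional to $(1-e^{-tc})/c$. For $t\le d^2$ this gives $\PP(tc_i\le1\mid t)\ge1/(4\log d)$. Since $\PP(t>d^2)\le m/d^2$, Chebyshev's inequality yields $\PP(N<N_0)=O(d^{-1}\log d)$. By \eqref{eq:Bsmall}, the expected number of indices with $c_i<d^{-2}$ is at most $2$. Hence $\PP(c_j<d^{-2},\,N\ge N_0)\le4/N_0$.
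\end{proof}

\subsection{Second Lyapunov exponent, large $d$}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $\alpha=\frac1{16}$, $K=d^{2\alpha}$, and $k=\lfloor d^{0.7}\rfloor$. We apply \eqref{eq:vol} in the natural extension, with the weights
\[
W_n=\operatorname{diag}(K,c_1^{-\alpha},\ldots,c_d^{-\alpha}),
\]
where $\bc$ is taken at time $n$. This $\bc$ determines all earlier digits. So it determines $U_n$ and the projection $\Pi$ onto $U_n$.

A direct calculation gives
\[
W_{n+1}AW_n^{-1}=\operatorname{diag}(1,\tau^\alpha,\ldots,\tau^\alpha)\,M,
\]
where $M$ is the identity except for the block
\[
\begin{pmatrix}a&\kappa\\K^{-1}&0\end{pmatrix},\qquad\kappa=Kc_j^\alpha,
\]
in the coordinates $0$ and $j$. With $X=X(M,U_n)$ we therefore have
\begin{equation}\label{eq:BX}
\E\log X_n\ge2\alpha(k-1)\lambda_1+\E\log X.
\end{equation}
At most two singular values of $M$ differ from $1$, so
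\begin{equation}\label{eq:Bcrude}
X\ge\|M^{-1}\|^{-4}\ge(2aK/c_j)^{-4}.
\end{equation}

On $\mathcal{G}$ we have $a=1$ and $1\le\kappa\le K$. Expand a unit $k$-vector of $U_n$ in the standard basis. The squared coefficients whose index sets contain both $0$ and $j$ sum to $P=\Pi_{00}\Pi_{jj}-\Pi_{0j}^2$. Sorting the index sets by their intersection with $\{0,j\}$, we find
\begin{align*}
X={}&(1-\Pi_{00}-\Pi_{jj}+P)+(1+K^{-2})(\Pi_{00}-P)\\
&+\kappa^2(\Pi_{jj}-P)+2\kappa\Pi_{0j}+\kappa^2K^{-2}P\\
\ge{}&1+K^{-2}\Pi_{00}-Y,
\end{align*}
where $Y=2\Pi_{00}\Pi_{jj}+2K|\Pi_{0j}|$. If $Y\le\frac12$, then $X\ge(1+K^{-2}\Pi_{00})(1-Y)$. Otherwise we use \eqref{eq:Bcrude}. In both cases we get, on $\mathcal{G}$,
\begin{equation}\label{eq:Bgood}
\log X\ge\tfrac12K^{-2}\Pi_{00}-CY\log d.
\end{equation}

Off $\mathcal{G}$, the same inequality holds after subtracting $C\log(ad/c_j)$ from its right side. By \eqref{eq:Bsmall}, this logarithm has second moment $O(\log^2d)$. So Lemma~\ref{lem:B} and the Cauchy--Schwarz inequality bound the expected correction by $O(d^{-1/2}\log^2d)$. The event $N<N_0$ contributes no more than this to $-\E\log X$.

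If $N\ge N_0$, then Lemma~\ref{lem:B} gives
\[
\E[\Pi_{jj}\mid\bc,t]\le\frac{2k}{N_0},\qquad\E[\Pi_{0j}^2\mid\bc,t]\le\frac2{N_0}.
\]
Since $k\log d/N_0=o(K^{-2})$, the terms of \eqref{eq:Bgood} that contain $\Pi_{00}$ have a nonnegative conditional expectation in total when $d$ is large. Hence
\[
\E\log X\ge-O(KN_0^{-1/2}\log d)-O(d^{-1/2}\log^2d)\ge-O(d^{-3/8}\log^2d).
\]
This error is $o(k\lambda_1)$, because $k\lambda_1\ge k/d\sim d^{-0.3}$. Now \eqref{eq:vol} and \eqref{eq:BX} give $\lambda_2\ge(\alpha-o(1))\lambda_1$.
\end{proof}

\section{Jacobi--Perron algorithm}\label{sec:JP}
\subsection{Definition}
It is convenient to put the largest homogeneous coordinate last. Let $\by=(y_1,\ldots,y_m)$ with $0<y_i<y_m$ for $i<m$. The digits are $a_i=\lfloor y_i/y_1\rfloor$, so that $a_1=1$ and $a_i\le a_m$. The algorithm maps $\by$ to
\[
\by'=(y_2-a_2y_1,\,\ldots,\,y_m-a_my_1,\,y_1).
\]
We have $\by=\by'A_J$, where
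\[
A_Ju=\Big(u_2,\ldots,u_m,\ \sum\nolimits_ia_iu_i\Big)^{\mathsf T}.
\]

\begin{theorem}\label{thm:J}
We have $\lambda_1(A_J)=O(1)$ and, uniformly for $(\log d)^2\le k\le\sqrt d$,
\[
\lambda_1(A_J)+\cdots+\lambda_k(A_J)\ge\tfrac1{480}\log k-O(1).
\]
In particular, for all sufficiently large $d$ we have $\lambda_2(A_J)\ge(\log d)^{-2}$, and the Jacobi--Perron algorithm is almost nowhere strongly convergent.
\end{theorem}

No formula for the invariant density is known, so we start from Lebesgue measure. We show that, given the past, most digits are independent and have a fair chance of being nonzero. Throughout, $d$ is large and all estimates are uniform in the time~$n$.

\subsection{Conditional distributions}
Give $\by^{(0)}$ the density proportional to $e^{-y_m}$ on the cone $\{0<y_i<y_m\}$. Its projectivization is uniform on $[0,1]^d$, and $\Gamma=y_m^{(0)}$ has a gamma distribution with mean $m$. In particular $\PP(\Gamma>2m)\le e^{-cm}$. Let $\by^{(n)}$ be the $n$-th iterate, and let $\cF_n$ be generated by the digits of the first $n$ steps.

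The matrices are unimodular. So, given $\cF_n$, the vector $\by^{(n)}$ has density proportional to $e^{-\by\cdot\bq}$ on a cone $\mathcal{C}_n$, where $\bq=A_J^{(n)}\mathbf{e}_m$. We have $0\le q_i\le q_m$ and $q_my_m^{(n)}\le\by^{(n)}\cdot\bq=\Gamma$. The cone is described by the Markov property of the algorithm:
\[
\mathcal{C}_n=\{\by>0:\ y_i<y_j\text{ for all }(i,j)\in\mathcal{R}_n\},
\]
where $\mathcal{R}_0=\{(i,m):i<m\}$ and
\begin{equation}\label{eq:Rn}
\mathcal{R}_{n+1}=\mathcal{R}_0\cup\{(i-1,j-1):\ (i,j)\in\mathcal{R}_n,\ i\ge2,\ a_i=a_j\}.
\end{equation}
Indeed, given the digits, an inequality $y_i<y_j$ puts no condition on $\by'$ if $i=1$ or $a_i<a_j$. Otherwise it is equivalent to $y'_{i-1}<y'_{j-1}$. Note that $i<j$ for every pair $(i,j)\in\mathcal{R}_n$.

Put $L=\lceil100\log d\rceil$, so that $(3/4)^L\le d^{-28}$. Call an index $i$ \emph{old} if $i\le m-L$, and \emph{young} otherwise. Let $B_n\in\cF_n$ be the event that $j$ is young for all $(i,j)\in\mathcal{R}_n$. Unless marked otherwise, coordinates and digits below are those of $\by^{(n)}$.

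\begin{lemma}\label{lem:J1}
\begin{enumerate}
\item For $2\le i\le m$ we have $\PP(a_i\ge1\mid\cF_n,y_2,\ldots,y_m)\ge y_i/y_m$. For $h\ge0$ we have $\E[y_m^{(n+h)}/y_m^{(n)}\mid\cF_n]\le(3/4)^h$.
\item We have $\PP(\min_iy_i\le\varepsilon y_m)\le2m^2\varepsilon+e^{-cm}$ and $\E\log^2(y_m/\min_iy_i)=O(\log^2d)$.
\item We have $\PP(B_n)=1-O(d^{-8})$. On $B_n$, given $\cF_n$ and the young coordinates, the old coordinates are independent. Each old $y_i$ has density proportional to $e^{-q_iy}$ on an interval $(0,b)$, where $b$ is one of the young coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The index $1$ is never the second member of a pair. So, given everything else, $y_1$ has a nonincreasing density on $(0,y_m)$. This proves the first claim. It also gives $\PP(a_m\ge2\mid\cF_n)\ge\frac12$, and hence $\E[1/a_m\mid\cF_n]\le\frac34$. The second claim follows by iteration, since $y_m'/y_m\le1/a_m$.

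(2) The points of $\mathcal{C}_n$ with $\min_iy_i>s$ form the set $\mathcal{C}_n+s(1,\ldots,1)$. Thus $\min_iy_i$ is conditionally exponential with rate $\sum_iq_i\le mq_m$. Therefore $\min_iy_i/y_m\ge E/(m\Gamma)$ for a standard exponential variable $E$, which gives both estimates.

(3) Translating $\mathcal{C}_n$ in the direction $\mathbf{e}_m$ shows in the same way that $g_n=y_m-\max_{i<m}y_i$ is conditionally exponential with rate $q_m$. So $\PP(g_n\le d^{-10}y_m^{(n)})=O(d^{-9})$.

Suppose that $(i,j)\in\mathcal{R}_n$ and $h=m-j\ge L$. By \eqref{eq:Rn}, this pair descends from $(i+h,m)\in\mathcal{R}_{n-h}$, and the two coordinates have had equal digits ever since. Hence
\[
g_{n-h}\le y_j^{(n)}-y_i^{(n)}\le y_m^{(n)}.
\]
By (1), we have $y_m^{(n)}\le d^{-10}y_m^{(n-h)}$ outside an event of probability $d^{-18}$. Summing over $h\le m$ gives the bound on $\PP(B_n)$. The last claim follows from the form of the density and of $\mathcal{C}_n$.
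\end{proof}

The proof of the next lemma uses the estimate behind the boundedness of the invariant density of a $\beta$-transformation; cf.\ \cite{Ren57}.

\begin{lemma}\label{lem:J2}
Let $n\ge L$, $i\le m-2L$, and $0<\varepsilon<1$. For every $\cF_{n-L}$-measurable variable $Z$ with values in $[0,1]$,
\[
\E[Z;\ y_i\le\varepsilon y_m]\le4\varepsilon\,\E Z+O(d^{-8}).
\]
If moreover $i\ge2$, then $\E[Z;\ a_i\ge1]\ge\frac1{16}\E Z-O(d^{-8})$.
\end{lemma}

\begin{proof}
Put $t_h=y_m^{(n-L+h)}$. The number $y_i^{(n)}$ is obtained by reducing $y_{i+L}^{(n-L)}$ successively modulo $t_1,\ldots,t_L$. These moduli depend only on the first $L$ coordinates of $\by^{(n-L)}$.

Work on $B_{n-L}$, and condition on $\cF_{n-L}$ and on all coordinates of $\by^{(n-L)}$ except the old coordinate with index $i+L$. By Lemma~\ref{lem:J1}(3), that coordinate has a nonincreasing density bounded by $q_m+1/b$, where $q_m$ and $b$ refer to time $n-L$. Reduction modulo $t$ turns a nonincreasing density $f$ into the nonincreasing density
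\[
\sum\nolimits_{l\ge0}f(y+lt)\le f(0)+1/t\qquad(0<y<t).
\]
So the conditional probability that $y_i^{(n)}\le\varepsilon t_L$ is at most
\[
\min\{1,\,t_L(q_m+1/b)\}+\varepsilon\sum_{h=1}^Lt_L/t_h.
\]

By Lemma~\ref{lem:J1}(1), the sum has conditional expectation at most $4$ given $\cF_{n-L}$. Outside an event of probability $O(d^{-8})$, we have $t_L\le d^{-20}t_0$, $t_0q_m\le2m$, and $t_0/b\le d^{11}$. So the minimum has expectation $O(d^{-8})$. This proves the first claim.

For the second claim, Lemma~\ref{lem:J1}(1) gives
\[
\E[Z;\ a_i\ge1]\ge\E[Zy_i/y_m]\ge\tfrac18\,\E[Z;\ y_i>\tfrac18y_m],
\]
and we apply the first claim with $\varepsilon=\frac18$.
\end{proof}

\subsection{Second Lyapunov exponent, large $d$}
\begin{proof}[Proof of Theorem~\ref{thm:J}]
By Lemma~\ref{lem:J1}(2), the second moments of $\log a_m$ are bounded in $n$. Hence $\frac1n\log\|\wedge^kA_J^{(n)}\|$ is bounded in $L^2$, and \eqref{eq:ose} holds in $L^1$ for our initial law.

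For $n\ge L$ and $\varepsilon\ge d^{-8}$, Lemma~\ref{lem:J2} gives $\PP(y_1\le\varepsilon y_m)=O(\varepsilon)$. Smaller values of $y_1/y_m$ are handled by Lemma~\ref{lem:J1}(2) and the Cauchy--Schwarz inequality. Thus $\E\log(y_m/y_1)=O(1)$. Since $y_m'=y_1$, we get $\lambda_1=O(1)$ from \eqref{eq:pos}.

Now apply \eqref{eq:vol} with the constant weights $W=\operatorname{diag}(e^{-(m-i)/k})_{1\le i\le m}$. The matrix $WA_JW^{-1}$ equals $e^{-1/k}$ times a cyclic permutation matrix times the matrix $M$ of Lemma~\ref{lem:row}, with
\[
b_i=a_ie^{(m+1-i)/k}.
\]
Therefore $\log X_n=\log X-2$, where $X=X(M,U_n)$. The projection $\Pi=\Pi^{(n)}$ onto $U_n$ is $\cF_n$-measurable. The first row of $M^{-1}$ has entries of modulus at most $a_m$. So Lemma~\ref{lem:row}, applied to $M^{-1}$, gives
\begin{equation}\label{eq:Jcrude}
X\ge(1+ma_m^2)^{-1}.
\end{equation}
The event $\mathcal{G}=B_n\cap\{a_m\le d^9\}$ has probability $1-O(d^{-7})$. By \eqref{eq:Jcrude} and Lemma~\ref{lem:J1}(2), its complement contributes at least $-o(1)$ to $\E\log X$.

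On $\mathcal{G}$, condition on $\cF_n$, on $y_1$, and on the young coordinates. The young digits are then known. By Lemma~\ref{lem:J1}(3), the digits $a_i$ with $2\le i\le m-L$ are independent, and their probability mass functions are nonincreasing. Every such law is a mixture of uniform laws on sets $\{0,\ldots,h\}$. We enlarge the probability space by the mixing variables $h_i$ and add them to the conditioning. Call the resulting $\sigma$-algebra $\cH$.

Given $\cH$, these digits are independent and uniform on $\{0,\ldots,h_i\}$. Their conditional variances are
\[
\operatorname{Var}a_i=\tfrac1{12}h_i(h_i+2)\ge\tfrac13(h_i/2)^2.
\]
Put $S=\sum_{i:\,h_i\ge1}\Pi_{ii}\in[0,k]$. We claim that, on $\mathcal{G}$,
\begin{equation}\label{eq:Jclaim}
\E[\log X\mid\cH]\ge\frac S{12k}\log\Big(1+\frac k8\Big)-\log2.
\end{equation}

Suppose first that $\Pi_{11}\le\frac12$. Then $X\ge\frac12(1+\|\Pi\bb\|^2)$ by Lemma~\ref{lem:row}, and
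\[
\E[\|\Pi\bb\|^2\mid\cH]\ge\sum\nolimits_i\Pi_{ii}\operatorname{Var}a_i\ge S/4.
\]
Lemma~\ref{lem:PZ} gives $\E[\log X\mid\cH]\ge\frac1{12}\log(1+S/8)-\log2$, and \eqref{eq:Jclaim} follows by concavity.

Suppose next that $\Pi_{11}>\frac12$. Then $X\ge(\Pi\bb)_1^2=e^{2m/k}Y^2$, where
\[
Y=\sum_{i=1}^m\Pi_{1i}a_ie^{(1-i)/k}=v_0+\sum_{i=2}^{m-L}v_ia_i
\]
with $\cH$-measurable coefficients. The constant term $v_0$ consists of $\Pi_{11}$ and the young terms. As $k\le\sqrt d$, we have
\[
v_0\ge\tfrac12-Ld^9e^{-(m-L)/k}\ge\tfrac14.
\]
Since $v_0=\E[Y\mid\cH]-\sum_iv_ih_i/2$, the Cauchy--Schwarz inequality gives $v_0^2\le(1+3m)\,\E[Y^2\mid\cH]$. By Lemma~\ref{lem:PZ}, with conditional probability at least $\frac1{12}$ we have $X\ge e^{2m/k}/(32(1+3m))$. Together with \eqref{eq:Jcrude}, this yields
\[
\E[\log X\mid\cH]\ge\frac m{6k}-O(\log d)\ge\frac{\sqrt d}6-O(\log d).
\]
This implies \eqref{eq:Jclaim} for large $d$, and the claim is proved.

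It remains to bound $S$ from below on average, for $n\ge L$. If $a_i\ge1$, then $h_i\ge1$. Moreover, applying the last part of Lemma~\ref{lem:row} $L$ times gives
\[
\sum_{i\le m-L}\big|\Pi^{(n)}_{ii}-\Pi^{(n-L)}_{i+L,i+L}\big|\le2L.
\]
We may thus replace $\Pi^{(n)}$ by $\Pi^{(n-L)}$ and apply Lemma~\ref{lem:J2} with $Z=\Pi^{(n-L)}_{i+L,i+L}$:
\begin{align*}
\E[S;\mathcal{G}]&\ge\sum_{i=2}^{m-2L}\E\big[\Pi^{(n-L)}_{i+L,i+L};\ a_i\ge1\big]-2L-o(1)\\
&\ge\frac{k-2L-1}{16}-2L-o(1)\ge\frac k{20}.
\end{align*}
The last step uses $k\ge(\log d)^2$. By \eqref{eq:Jclaim}, we obtain $\E\log X_n\ge\frac1{240}\log k-O(1)$, and \eqref{eq:vol} gives the asserted bound for $\lambda_1+\cdots+\lambda_k$.

Finally take $k=\lceil(\log d)^2\rceil$. Since $\lambda_1=O(1)$, we get $\lambda_2\ge(\log k)/(500k)\ge(\log d)^{-2}$ for all sufficiently large~$d$.
\end{proof}

\section{Comparison between the algorithms}\label{sec:comp}
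Table~\ref{tab} sets our results beside the earlier theorems and the simulations of \cite{BST21}.

\begin{table}[ht]
\begin{tabular}{l|c|c|c}
& $\lambda_2<0$, known & $\lambda_2>0$, proved here & $\lambda_2>0$, simulated\\\hline
Selmer & $d=2,3$ & $d\ge50$ & $d\ge4$\\
Brun & $d=2,3$ & all large $d$ & $d\ge10$\\
Jacobi--Perron & $d=2$ & all large $d$ & $d\ge10$
\end{tabular}
\medskip
\caption{The sign of the second Lyapunov exponent}\label{tab}
\end{table}

For each algorithm, the sign of $\lambda_2$ is now undecided in only finitely many dimensions. For Selmer's algorithm these are $4\le d\le49$. The simulated value for $d=4$ is only $0.00176$, and our estimates are far too coarse to detect it. The thresholds in Theorems~\ref{thm:B} and~\ref{thm:J} are effective, but the proofs make them very large and we have not computed them. We also do not determine the asymptotic behaviour of $\eta^*(A_B)$ or $\eta^*(A_J)$. The intermediate algorithm and the triangle algorithm, which were simulated in \cite{BST21} as well, are not covered by our results.

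\end{document}
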